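\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{la}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{numba}[thm]{\!\!}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cg}{{\mathfrak g}}
\newcommand{\ch}{{\mathfrak h}}
\newcommand{\ve}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\wb}{\overline}
\newcommand{\dto}{\dashrightarrow}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\evol}{evol}
\DeclareMathOperator{\Evol}{Evol}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\begin{center}
{\Large\bf Simplicity of the groups of real analytic Hamiltonian,
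exact volume-preserving and contact diffeomorphisms}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
Let $M$ be a closed connected real analytic manifold with a real
analytic symplectic form, volume form or contact structure.
We prove that the corresponding group of real analytic diffeomorphisms
(Hamiltonian, exact volume-preserving, or contact isotopic to the identity)
is simple as an abstract group. Thus the theorems of Banyaga, Thurston
and Rybicki hold in the analytic category. The number of conjugates of a
given non-trivial element needed to express a time-one map is bounded
linearly in an $L^1$-norm of its generator. We also determine all normal
subgroups of the identity components of the analytic symplectic and
volume-preserving diffeomorphism groups. The proofs take place in a group
of curves known from the regularity theory of infinite-dimensional Lie groups.
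\end{abstract}

\section*{Introduction and statement of the results}
Let $M$ be a compact connected real analytic manifold without boundary,
of dimension $n\geq 2$. We assume that $M$ carries one of the following real
analytic structures:
\begin{itemize}
\item[(S)] a symplectic form $\omega$;
\item[(V)] a volume form $\omega$, where $n\geq 3$ (area forms belong to (S));
\item[(K)] a contact structure $\cC\sub TM$, not necessarily co-orientable.
\end{itemize}
In cases (S) and (V), let $p$ be the degree of $\omega$ and
$V:=\Lambda^{p-2}T^*M$. A section $u$ of $V$ determines a vector field $X_u$
by $i_{X_u}\omega=du$. In case (K), let $V:=TM/\cC$ and let $X_u$ be the unique
contact vector field which projects to~$u$. We call $u$ a \emph{potential}.
The time-one maps of the fields $X_{u_t}$, for smooth families $(u_t)_{t\in[0,1]}$ of potentials,
form a group $G^\infty$. It is the group of Hamiltonian diffeomorphisms, the group of
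exact volume-preserving diffeomorphisms, or the identity component of the
contactomorphism group, respectively.

The group $G^\infty$ is simple, by theorems of Banyaga \cite{Ba1} for (S),
Thurston for (V) (see \cite[Chapter~5]{Ba2}), and Rybicki \cite{Ryb} for
co-orientable~(K). Each proof first breaks a diffeomorphism into factors with
small supports. Real analytic diffeomorphisms admit no such factorization,
and these proofs leave open whether
\[
G:=G^\infty\cap\Diff^\omega(M)
\]
is simple, or even perfect. We settle this problem in all three cases.

\medskip\noindent
{\bf Theorem A.} \emph{In each of the cases} (S), (V) \emph{and} (K),
\emph{the group $G$ is simple.}

\medskip
Normal subgroups are not assumed to be closed here. Theorem~A follows from a quantitative
result. Let $M_r$, for $0<r\leq\rho$, be the tube of radius $r$ around $M$
in a complexification (see \ref{tubes}). Let $E_r$ be the Banach space of bounded
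holomorphic potentials on $M_r$, and $P_r:=C([0,1],E_r)$. Both carry supremum
norms, denoted $\|\cdot\|_r$. The elements which are real on $M$ form the subspaces
$E_r^\R$ and $P_r^\R$. For $\gamma\in P:=\bigcup_r P_r^\R$, we write
$\Evol(\gamma)(t)$ for the flow of $X_{\gamma(t)}$ from time $0$ to time~$t$, and
$\evol(\gamma):=\Evol(\gamma)(1)$. Then $\evol(P)=G$ (Lemma~\ref{onto}).

\medskip\noindent
{\bf Theorem B.} \emph{Let $f\in G\setminus\{\id\}$ and $R\in\,]0,\rho]$.
There is $C>0$ such that, for each $\gamma\in P_R^\R$, the diffeomorphism
$\evol(\gamma)$ is a product of at most
\[
C\Big(1+\int_0^1\|\gamma(t)\|_R\,dt\Big)
\]
elements, each conjugate in $G$ to $f$ or $f^{-1}$.}

\medskip
Let $\Aut^\omega$ be the group of all real analytic diffeomorphisms preserving
the given structure. In cases (S) and (V), let $G_+\sub\Aut^\omega$ consist of those
which are smoothly isotopic to $\id$ through $\omega$-preserving diffeomorphisms,
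and let $\Gamma\sub H^{p-1}(M,\R)$ be the flux group.

\medskip\noindent
{\bf Theorem C.}
\begin{itemize}
\item[(a)] \emph{Each non-trivial subgroup of $\Aut^\omega$ normalized by $G$ contains~$G$.}
\item[(b)] \emph{In cases} (S) \emph{and} (V), \emph{we have $[G_+,G_+]=G$ and
$G_+/G\cong H^{p-1}(M,\R)/\Gamma$. The non-trivial normal subgroups of $G_+$ are
the preimages of the subgroups of this quotient.}
\end{itemize}

Our starting point is Gl\"ockner's approach to regularity of Lie groups \cite{Glo}.
He treats the vector space of Lie algebra-valued curves as a group on which $\evol$
is a homomorphism, so that information near the zero curve can be propagated
\cite[\S6]{Glo}. For potentials, and with right in place of left evolutions, the multiplication is
\begin{equation}\label{star}
(\gamma*\eta)(t):=\gamma(t)+\Evol(\gamma)(t)_*\,\eta(t).
\end{equation}
In case (S), this is the familiar product of Hamiltonians.
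Since $P$ is a vector space, we can cut off potentials and correct them by solving
$\bar\partial$-equations, and the resulting diffeomorphisms still preserve
the structure. No chart for $G$ is needed.

This leads to a substitute for fragmentation. Call a map between complex Banach spaces
with conjugations \emph{admissible} if it is defined and holomorphic on a $0$-neighbourhood,
vanishes at~$0$, and takes real elements to real elements. We denote such maps by a dashed arrow.
For $\xi\in T_x^*M$, write $g^*\xi:=\xi\circ T_{g^{-1}(x)}g$.

\medskip\noindent
{\bf Theorem D.} \emph{Let $g_1,\ldots,g_m\in\Aut^\omega$ satisfy
\begin{equation}\label{contr}
\min_{j}|g_j^*\xi|<\tfrac18|\xi|\quad\mbox{for all non-zero $\xi\in T^*M$.}
\end{equation}
For each sufficiently small $r>0$, there are $r'\in\,]r,2r]$ and indices
$j(1),\ldots,j(\ell)$ with the following property. For each $s\in\,]r,r'[$,
there are admissible maps $\alpha_1,\ldots,\alpha_\ell,\beta\colon P_s\dto P_{r'}$ such that
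\[
\gamma=\big((g_{j(1)})_*\alpha_1(\gamma)\big)*\cdots*
\big((g_{j(\ell)})_*\alpha_\ell(\gamma)\big)*\beta(\gamma)
\]
for all $\gamma\in P_s^\R$ close to $0$.}

\medskip
Thus, up to conjugation, each factor is holomorphic on a \emph{larger} tube than~$\gamma$.
In (\ref{contr}), the index $j$ may depend on the direction of $\xi$ as well as on its base point.
This is essential, as a volume-preserving map cannot contract all directions at once.
We shall see that every non-trivial normal subgroup of $G$ contains such a family.

\medskip\noindent
{\bf Earlier work.} The closest results in the analytic category concern
diffeomorphisms without a preserved structure. Herman \cite{Her} proved that
$\Diff^\omega(\mathbb T^n)_0$ is simple. Tsuboi \cite{Ts1,Ts2} proved that
$\Diff^\omega(M)_0$ is perfect for several classes of manifolds with circle actions.
We know of no earlier instance of Theorem~A, even for area-preserving maps of the $2$-sphere.
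For smooth Hamiltonian diffeomorphisms, a local bound on the commutator length,
comparable to Theorem~B, is due to Edtmair~\cite{Edt}.

\medskip\noindent
{\bf Sources of the methods.} Besides (\ref{star}), we take from \cite[\S\S14--15]{Glo}
the control of arbitrarily long products by the sum of the sizes of their factors
(local $\mu$-convexity), the subdivision of curves, and the use of compact inclusions
between Banach steps. Lemma~\ref{split} is an analogue for $(P,*)$ of
Forstneri\v{c}'s splitting lemma for biholomorphic maps \cite[Theorem~4.1]{For},
and follows his iteration scheme. The enlargement of a domain in small steps is Grauert's
bump method. The plan of improving a diffeomorphism by conjugation and then solving
a fixed point equation goes back to Mather's work in finite differentiability~\cite{Mat}.

\section{Preliminaries and notation}
From now on, ``analytic'' means real analytic. A subset of $\C^N$ is called
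\emph{symmetric} if it is invariant under complex conjugation.

\begin{numba}\label{tubes}
By Morrey's embedding theorem \cite{Mor} and inverse stereographic projection,
we may assume that $M$ is an analytic submanifold of the unit sphere in some $\R^N$.
We use the induced Riemannian metric, and write $\pi$ for the analytic nearest point
retraction of a neighbourhood of $M$ onto~$M$.
Let $M^*\sub\C^N$ be a symmetric complexification with $M^*\cap\R^N=M$.
The function $|\im z|^2$ on $M^*$ has a non-degenerate minimum along~$M$.
After shrinking $M^*$, we thus find $\rho>0$ such that $M^*$ is a closed complex
submanifold of $\{z\in\C^N\colon|\im z|<2\rho\}$, and the tubes
\[
M_r:=\{z\in M^*\colon|\im z|<r\}\qquad(0<r\leq2\rho)
\]
are connected and form a basis of neighbourhoods of $M$ in $M^*$.
As $\sum z_j^2=1$ on~$M^*$, we have
\begin{equation}\label{quadric}
|x|^2=1+|y|^2\quad\mbox{for all $x+iy\in M^*$.}
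\end{equation}
In particular, $M_r$ is relatively compact in $M_s$ if $r<s$.

The group $\Aut^\omega$ acts on potentials, and $X_{g_*u}=g_*X_u$.
Let $L_uv$ be the Lie derivative of the potential $v$ along $X_u$.
This is a bidifferential operator with analytic coefficients, of order $\leq2$ in $u$
and $\leq1$ in~$v$. We take $\rho$ so small that $V$ and $L$ extend holomorphically to~$M^*$.
Norms of sections refer to a fixed conjugation-invariant hermitian metric.
\end{numba}

\begin{numba}\label{group}
Let $\gamma\in P$. Solutions of holomorphic differential equations depend holomorphically
on their initial values. Hence the maps $\Evol(\gamma)(t)^{\pm1}$ extend holomorphically
to a tube independent of~$t$, continuously in~$t$. Thus (\ref{star}) defines an element of~$P$.
Differentiation shows that $\Evol(\gamma*\eta)(t)=\Evol(\gamma)(t)\circ\Evol(\eta)(t)$.
It follows that $(P,*)$ is a group with neutral element $0$ and inverse
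$\gamma^{-1}(t)=-\Evol(\gamma)(t)^*\gamma(t)$, and that $\evol$ is a homomorphism. Moreover,
\begin{equation}\label{conj}
\evol(g_*\gamma)=g\circ\evol(\gamma)\circ g^{-1}\quad\mbox{for $g\in\Aut^\omega$.}
\end{equation}
\end{numba}

\begin{numba}\label{tau}
Given $\tau\geq1$, we make $\C^N$ a real Euclidean space with
\[
\langle x+iy,x'+iy'\rangle:=x\cdot x'+\tau^2\,y\cdot y'.
\]
Let $|\cdot|_\tau$ be the norm, $D(b)$ the open ball of radius $b$ around~$0$,
and $S^\delta:=S+D(\delta)$ for $S\sub\C^N$. By (\ref{quadric}),
\[
M_r=M^*\cap D(b(r)),\quad\mbox{where}\quad b(r):=\sqrt{1+(1+\tau^2)r^2}.
\]
For a symmetric open set $U$ with $M\sub U\sub D(b(\rho))$, let $E(U)$ be the Banach space
of bounded holomorphic sections of $V$ over $U\cap M^*$, and $P(U):=C([0,1],E(U))$.
Both norms are denoted $\|\cdot\|_U$. An element is \emph{real} if it is fixed by the natural
conjugation. Each real element of $P(U)$ restricts to an element of~$P$,
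for which we use the same letter.

The closure of $M_\rho$ is covered by finitely many charts. Cauchy's estimates and the
mean value inequality therefore provide $C_1\geq1$, which may depend on $\tau$ but not on~$U$, such that
\begin{equation}\label{cauchy}
\|L_uv\|_U\leq\frac{C_1}{\delta^2\delta'}\,\|u\|_{U^\delta}\|v\|_{U^{\delta'}},
\qquad
\|v\|_U\leq\frac{C_1}{\delta^n}\,\|v\|_{L^2(U^\delta\cap M^*)}
\end{equation}
for holomorphic sections $u,v$, whenever $\delta,\delta'\in\,]0,1]$ and
$U^\delta,U^{\delta'}\sub D(b(\rho))$.
\end{numba}

\begin{numba}\label{scv}
We need two results from complex analysis.
\begin{itemize}
\item[(a)] \emph{There is a constant $C$ such that, on every Stein open set $\Omega\sub M_\rho$,
each smooth, square integrable, $\bar\partial$-closed $V$-valued $(0,1)$-form $\phi$ is equal to
$\bar\partial v$ for a smooth section $v$ with $\|v\|_{L^2}\leq C\|\phi\|_{L^2}$.}
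This is H\"ormander's estimate in the form \cite[Th\'eor\`eme~4.1]{Dem}.
Apply it to $V\otimes\Lambda^nTM^*$, with its metric multiplied by $e^{-a|z|^2}$.
For large~$a$, this bundle is uniformly Nakano positive over $M_\rho$, and the weight
is bounded above and below there. The solution of least norm depends linearly on~$\phi$.
\item[(b)] \emph{If $s<s'\leq\rho$, then each element of $E_{s'}^\R$ is a limit in $E_s$ of
elements of $E_\rho^\R$.} This is the Runge theorem for sections of vector bundles
\cite[\S5.6]{Hor}, applied to the strictly plurisubharmonic exhaustion function
$(4\rho^2-|\im z|^2)^{-1}$ of $M^*$, followed by averaging with the conjugate.
\end{itemize}
\end{numba}

\begin{numba}\label{jets}
Let $\cg$ be the Lie algebra of all $X_u$ with $u$ analytic.
Analytic potentials are $C^\infty$-dense in the smooth ones, so they realize arbitrary finite jets
at finitely many points. Consequently, the closure of $j_x^\infty\cg$ is the Lie algebra
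$\mathfrak l_x$ of all formal vector fields at $x$ which preserve the structure.
In standard local coordinates, $\mathfrak l_x$ is one of Cartan's algebras $H_n$, $S_n$, $K_n$.
We use the classical fact that \emph{its only closed ideals are $\{0\}$ and $\mathfrak l_x$}
(see \cite{SaS} or \cite{Kac}; the real case follows from the complex one by complexifying an ideal).

The fields in $\cg$ take all values in $T_xM$, and $\dim j_x^1\cg$ is independent of~$x$.
Let $\mathfrak i_x\sub\mathfrak{gl}(T_xM)$ consist of the linear parts of those $X\in\cg$ which vanish at~$x$.
Then:
\begin{itemize}
\item[(a)] For each $\xi\in T_x^*M$, there is $A\in\mathfrak i_x$ with $\xi\circ A=\xi$.
\item[(b)] In cases (V) and (K), no non-zero element of $V_x^*\otimes|\Lambda^nT_x^*M|$
is annihilated by $\mathfrak i_x$. Here the second factor is the line of densities.
\end{itemize}
In cases (S) and (V), the algebra $\mathfrak i_x$ is symplectic or special linear.
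This gives (a). It gives (b) as well, since $\Lambda^{n-2}\R^n$ is a non-trivial irreducible
$\mathfrak{sl}_n$-module for $n\geq3$.
In case (K), take coordinates with $\cC=\ker(dz+\sum(x_idy_i-y_idx_i))$.
Then $\mathfrak i_x$ contains the symplectic Lie algebra in the variables $x_i,y_i$, and also
$A_0:=2z\partial_z+\sum(x_i\partial_{x_i}+y_i\partial_{y_i})$.
Write $\xi=a\,dz+\xi'$ with $\xi'(\partial_z)=0$, and choose $A_1$ in the symplectic algebra
with $\xi'\circ A_1=\xi'$. Then $A:=\frac12(A_0+A_1)$ proves~(a).
Finally, the Lie derivative along $A_0$ acts on the line in (b) by $2+(n+1)\neq0$.
\end{numba}

\section{Auxiliary results}
In the first lemma, $E_r$ may be formed with any analytic vector bundle over~$M$ in place of~$V$.

\begin{la}\label{green}
Let $\cG$ be the Green operator of a formally self-adjoint elliptic differential operator
of second order with analytic coefficients. For each $r>0$ for which $E_r$ is defined, there is $s>0$ such that
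$\cG$ maps $E_r$ boundedly into $E_s$.
\end{la}
\begin{proof}
Solutions of analytic elliptic systems with analytic right-hand side are analytic \cite{MaN}.
Hence $\cG$ preserves analyticity, and $E_r$ is the union of the absolutely convex sets
$\{u\in E_r\colon \cG u\in E_{1/k},\ \|\cG u\|_{1/k}\leq k\}$, for large $k\in\N$.
They are closed, by Montel's theorem and the $L^2$-continuity of~$\cG$.
By Baire's theorem, one of them is a $0$-neighbourhood.
\end{proof}

In particular, $\cG$ preserves families of sections which are analytic in $(t,x)\in[0,1]\times M$,
since these are the analytic curves in the spaces~$E_r$.

\begin{la}\label{onto}
If the time-one map $f$ of a continuous curve of smooth potentials is analytic, then $f$ is also the
time-one map of a family of potentials which is analytic in $(t,x)$. Consequently, $\evol(P)=G$.
\end{la}
\begin{proof}
Let $F_t$ be the given flow. Approximate $(t,x)\mapsto F_t(x)\in\R^N$ by a polynomial map $a_t(x)$,
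in $C^2(M,\R^N)$ and uniformly in~$t$. Then
\[
f_t:=\pi\circ\big(a_t+(1-t)(\id-a_0)+t(f-a_1)\big)
\]
is an analytic isotopy from $\id$ to $f$. It can be taken as $C^2$-close to $F_t$ as we wish,
and is then homotopic to $F_t$ with fixed endpoints.

Cases (S) and (V). Let $\cG$ be the Green operator of the Hodge Laplacian and $I:=d^*\cG$, so that
$dI\theta=\theta$ for exact forms~$\theta$. The forms $\theta_t:=f_t^*\omega-\omega$ are exact and small,
and vanish for $t\in\{0,1\}$. Following Moser \cite{Mos}, define $Y_{t,s}$ for $s\in[0,1]$ by
$i_{Y_{t,s}}(\omega+s\theta_t)=-I\theta_t$, and let $\psi_{t,s}$ be its flow in~$s$.
This flow is analytic in all variables, equals $\id$ for $t\in\{0,1\}$, and satisfies
$\psi_{t,1}^*f_t^*\omega=\omega$. Replacing $f_t$ with the homotopic isotopy $f_t\circ\psi_{t,1}$,
we may assume that $f_t^*\omega=\omega$.

Let $Z_t$ be the generator of $f_t$. Choose analytic vector fields $Y_1,\ldots,Y_k$ such that the
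$i_{Y_j}\omega$ form a basis of the harmonic $(p-1)$-forms, and write
\[
\int_0^t[i_{Z_s}\omega]\,ds=\sum_jc_j(t)[i_{Y_j}\omega]\quad\mbox{in $H^{p-1}(M,\R)$.}
\]
The functions $c_j$ are analytic. For $t=1$, the value of the left-hand side on a cycle is the integral
of $\omega$ over the chain swept out by that cycle. As $\omega$ is closed, this value is the same
as for~$F_t$, namely~$0$. Thus $c_j(0)=c_j(1)=0$, and
\[
\exp(-c_1(t)Y_1)\circ\cdots\circ\exp(-c_k(t)Y_k)\circ f_t
\]
is again an analytic isotopy from $\id$ to~$f$. Its generator $Z'_t$ satisfies $[i_{Z_t'}\omega]=0$,
because all factors preserve $\omega$ and act trivially on cohomology.
So $I(i_{Z_t'}\omega)$ is the required family.

Case (K). The contact structure $f_t^*\cC$ is the graph of a $C^1$-small bundle map
$\theta_t\colon\cC\to\cC^\perp$, with $\theta_0=\theta_1=0$. Hence the graphs $\cC_{t,s}$ of $s\theta_t$
are contact structures for $s\in[0,1]$. There is a unique field $Y_{t,s}$ tangent to $\cC_{t,s}$ such that
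$\partial_s\alpha+i_{Y_{t,s}}d\alpha$ vanishes on $\cC_{t,s}$, where $\alpha=\alpha_{t,s}$ is any
family of local defining forms. It is analytic in all variables and vanishes for $t\in\{0,1\}$.
As in the proof of Gray's theorem \cite[\S2.2]{Gei}, its flow $\psi_{t,s}$ takes $\cC$ to $\cC_{t,s}$.
Thus $f_t\circ\psi_{t,1}$ is an analytic contact isotopy from $\id$ to~$f$, and its generator
modulo $\cC$ is the required family.

The families just constructed are smooth and belong to~$P$. Applying the result to elements of
$\evol(P)$ and of $G$ gives both inclusions in $\evol(P)=G$.
\end{proof}

The next lemma plays the role of local $\mu$-convexity. Its constant does not depend on the number of factors.

\begin{la}\label{long}
For each $\tau\geq 1$, there is $c\geq1$ with the following property. Let $U$ be as in {\rm\ref{tau}},
$\delta\in\,]0,1]$ and $U^\delta\sub D(b(\rho))$. Fix signs $\ve_i\in\{\pm1\}$.
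For each finite or infinite sequence of curves $\gamma_i\in P(U^\delta)$ with
$\Sigma:=\sum_i\|\gamma_i\|_{U^\delta}<\delta^3/c$, there are $w_i\in P(U)$ such that:
\begin{itemize}
\item[\rm(a)] $w_i$ is a holomorphic function of $(\gamma_1,\ldots,\gamma_i)$, and is real if these curves are real;
\item[\rm(b)] $\|w_i-\ve_i\gamma_i\|_U\leq c\,\delta^{-3}\,\Sigma\,\|\gamma_i\|_{U^\delta}$;
\item[\rm(c)] for real curves, $\gamma_1^{\ve_1}*\cdots*\gamma_l^{\ve_l}=w_1+\cdots+w_l$ in $P$, for each~$l$.
\end{itemize}
\end{la}
\begin{proof}
We use Ovsyannikov's method. Let $u_1,\ldots,u_k,v\in E(U^\delta)$. Apply (\ref{cauchy}) successively
on $U$ and the sets $U^{j\delta/(2k)}$ with $0<j<k$, allowing a margin $\delta/2$ for the~$u_j$. This gives
\[
\|L_{u_1}\cdots L_{u_k}v\|_U\leq(8C_1k\delta^{-3})^k\,
\|u_1\|_{U^\delta}\cdots\|u_k\|_{U^\delta}\|v\|_{U^\delta}.
\]
Set $c:=16eC_1$. For a piecewise continuous curve $\theta\colon[0,T]\to E(U^\delta)$ with
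$\|\theta\|_{L^1}<\delta^3/c$, consider
\begin{equation}\label{dyson}
W_\theta v:=\sum_{k=0}^\infty(-1)^k\int_{T\geq t_1\geq\cdots\geq t_k\geq0}
L_{\theta(t_1)}\cdots L_{\theta(t_k)}v\;dt_1\cdots dt_k.
\end{equation}
Since $k^k/k!\leq e^k$, the $k$-th term has norm at most
$(\frac c2\delta^{-3}\|\theta\|_{L^1})^k\|v\|_{U^\delta}$ in $E(U)$. So the series converges, and
\begin{equation}\label{dysonest}
\|W_\theta v-v\|_U\leq c\,\delta^{-3}\|\theta\|_{L^1}\|v\|_{U^\delta}.
\end{equation}
Suppose that $\theta$ and $v$ are real, and let $\varphi_t$ be the flow of $X_{\theta(t)}$ on~$M$.
The sections $v_t:=W_{\theta|_{[0,t]}}v$ solve $\partial_tv_t=-L_{\theta(t)}v_t$ on~$M$.
Hence $\varphi_t^*v_t$ is constant, and $W_\theta v=(\varphi_T)_*v$ on~$M$.

For real curves $\gamma_i$, formula (\ref{star}) yields
\[
(\gamma_1^{\ve_1}*\cdots*\gamma_l^{\ve_l})(t)=\sum_{i=1}^l\ve_i\,(\psi_{i,t})_*\gamma_i(t).
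\]
Here $\psi_{i,t}$ is the product of the maps $\Evol(\gamma_j)(t)^{\ve_j}$, in increasing order, over $j<i$ if
$\ve_i=1$ and over $j\leq i$ if $\ve_i=-1$. The maps $\Evol(\gamma_j)(t)$ and $\Evol(\gamma_j)(t)^{-1}$ are
the time-one maps of $s\mapsto t\gamma_j(ts)$ and $s\mapsto-t\gamma_j(t-ts)$, respectively.
Concatenating these curves, we obtain a curve $\theta_{i,t}$ whose flow ends at $\psi_{i,t}$.
Its definition makes sense for complex $\gamma_j$ as well. It is linear in $(\gamma_1,\ldots,\gamma_i)$,
continuous in $t$ for the supremum norm, and $\|\theta_{i,t}\|_{L^1}\leq\Sigma$.

Put $w_i(t):=\ve_iW_{\theta_{i,t}}\gamma_i(t)$. Then (c) holds, and (b) follows from (\ref{dysonest}).
Finally, (\ref{dyson}) expresses $w_i$ as a uniformly convergent series of continuous polynomials which
commute with conjugation. This proves~(a).
\end{proof}

\begin{numba}\label{words}
We use the sum in (c) to regard $\gamma_1^{\ve_1}*\cdots*\gamma_l^{\ve_l}$ as an element of $P(U)$,
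also for complex curves. Then
\begin{equation}\label{quad}
\Big\|\gamma_1^{\ve_1}*\cdots*\gamma_l^{\ve_l}-\sum_i\ve_i\gamma_i\Big\|_U\leq c\,\delta^{-3}\Sigma^2.
\end{equation}
In particular, if $s<s'\leq\rho$, each such word defines an admissible map $(P_{s'})^l\dto P_s$ whose
derivative at $0$ is $(\gamma_i)_i\mapsto\sum_i\ve_i\gamma_i$.
\end{numba}

\section{Proof of Theorem D}
Call $(K,A,B)$ a \emph{splitting triple} if $K$, $A$ and $B$ are compact symmetric subsets of
$D(b(\rho))$ such that $M\sub K\sub A\cap B$, the union $A\cup B$ is convex, and
$A\setminus K$ and $B\setminus K$ have disjoint closures.

\begin{la}\label{split}
Let $(K,A,B)$ be a splitting triple. For each sufficiently small $\delta>0$, there are admissible maps
$\alpha\colon P(K^\delta)\dto P(A^{\delta/8})$ and $\beta\colon P(K^\delta)\dto P(B^{\delta/8})$ such that
$\gamma=\alpha(\gamma)*\beta(\gamma)$ in $P$, for all real $\gamma$ close to~$0$.
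\end{la}
\begin{proof}
Take $\delta\leq1$ so small that $(A\cup B)^\delta\sub D(b(\rho))$ and there is a smooth function
$\chi\colon\C^N\to[0,1]$ with $\chi=0$ on $(A\setminus K)^\delta$ and $\chi=1$ on $(B\setminus K)^\delta$.

Step 1: the linear problem. Let $0<s'<s\leq\delta$ and $u\in E(K^s)$.
Since $A^s=K^s\cup(A\setminus K)^s$, the section $\chi u$ extends by zero to a smooth section over $A^s\cap M^*$.
Likewise, $(\chi-1)u$ extends by zero to $B^s\cap M^*$. The form $\bar\partial\chi\otimes u$ extends by zero to
a smooth $\bar\partial$-closed form $\phi$ on $\Omega:=(A\cup B)^s\cap M^*$.
The set $\Omega$ is Stein, being a closed submanifold of a convex open subset of~$\C^N$.
Let $v$ be the solution of least norm of $\bar\partial v=\phi$, and set
\[
S_Au:=\chi u-v,\qquad S_Bu:=(\chi-1)u-v.
\]
By \ref{scv}\,(a) and (\ref{cauchy}), we obtain linear operators from $E(K^s)$ to $E(A^{s'})$ and $E(B^{s'})$ with
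\begin{equation}\label{linsplit}
S_Au-S_Bu=u\ \mbox{ in $E(K^{s'})$},\qquad\|S_A\|,\|S_B\|\leq C_2(s-s')^{-n},
\end{equation}
where $C_2$ is independent of $s$ and~$s'$. After averaging the operators with their conjugates,
they also preserve real elements. We apply them to curves pointwise in~$t$.

Step 2: iteration. For $k\geq0$, put $s_k:=\delta(\frac12+2^{-k-1})$ and $d_k:=\delta2^{-k-3}$, so that
$s_{k+1}=s_k-2d_k$. Start with $\gamma_0:=\gamma$. Given $\gamma_k\in P(K^{s_k})$, use Step~1 with
$s=s_k$ and $s'=s_k-d_k$ to define
\[
a_k:=S_A\gamma_k,\qquad b_k:=S_B\gamma_k,\qquad
\gamma_{k+1}:=a_k^{-1}*\gamma_k*b_k\in P(K^{s_{k+1}}).
\]
Let $e_k:=\|\gamma_k\|_{K^{s_k}}$. By (\ref{linsplit}), there is $\Lambda\geq2$, independent of $k$ and~$\gamma$, such that
\[
\|a_k\|+e_k+\|b_k\|\leq\Lambda^{k+1}e_k\quad\mbox{and}\quad c\,d_k^{-3}\leq\Lambda^{k+1}.
\]
By Lemma~\ref{long}, $\gamma_{k+1}$ is defined if $\Lambda^{2k+2}e_k<1$.
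As $-a_k+\gamma_k+b_k=0$, estimate (\ref{quad}) then gives $e_{k+1}\leq\Lambda^{3k+3}e_k^2$.
If $e_0<\Lambda^{-6}$, induction shows that all steps are defined, and that
\[
e_k\leq\Lambda^{-3k}e_0,\qquad\|a_k\|+\|b_k\|\leq\Lambda^{1-2k}e_0.
\]
All these curves depend holomorphically on $\gamma$ and are real if $\gamma$ is real.

Step 3: passage to the limit. We have $a_k\in P(A^{\delta/2})$ and $b_k\in P(B^{\delta/2})$ for all~$k$.
By Lemma~\ref{long}\,(b), the products $a_0*\cdots*a_k$ and $b_0*\cdots*b_k$ converge in
$P(A^{\delta/4})$ and $P(B^{\delta/4})$, uniformly for $\gamma$ in a $0$-neighbourhood.
Their limits $a_\infty$ and $b_\infty$ are thus admissible functions of~$\gamma$. For real $\gamma$, we have
\[
(a_0*\cdots*a_k)*\gamma_{k+1}=\gamma*(b_0*\cdots*b_k)\quad\mbox{in $P$.}
\]
The product is continuous near $0$ as a map from $P(K^{\delta/4})^2$ to $P(K^{\delta/8})$.
Hence $a_\infty=\gamma*b_\infty$ in~$P$. Take $\alpha(\gamma):=a_\infty$ and
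$\beta(\gamma):=b_\infty^{-1}\in P(B^{\delta/8})$.
\end{proof}

We now construct splitting triples. For a non-empty compact set $S\sub\C^N$, let
$\sigma_S(\nu):=\max_{z\in S}\langle z,\nu\rangle$ be its support function.
In the next lemma, all norms are $|\cdot|_\tau$.

\begin{la}\label{bump}
Let $1<b<b_1<b(\rho)$ and $\kappa:=\sqrt{b_1^2-b^2}$. Let $K$ be compact, convex and symmetric with
$\wb{D(b)}\sub K\sub\wb{D(b_1)}$, let $Q\sub D(b(\rho))$ be non-empty, compact and symmetric, and let $|q|_\tau=b_1$.
Assume that $\sigma_Q(\nu)<b$ for all unit vectors $\nu$ with $|b\nu-q|_\tau\leq3\kappa$. Then
\[
K,\qquad A:=\conv(K\cup Q),\qquad B:=\conv(K\cup\{q,\bar q\})
\]
form a splitting triple.
\end{la}
\begin{proof}
By symmetry, the hypothesis also holds for~$\bar q$. Expanding the square shows that, for a unit vector~$\nu$,
\begin{equation}\label{cap}
|z|_\tau\leq b_1\ \mbox{ and }\ \langle z,\nu\rangle\geq b\quad\Longrightarrow\quad|z-b\nu|_\tau\leq\kappa.
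\end{equation}
Since $\sigma_K\geq b$ on unit vectors, (\ref{cap}) and the hypothesis imply that the open cones
$O_1:=\{\sigma_Q>\sigma_K\}$ and $O_2:=\{\sigma_{\{q,\bar q\}}>\sigma_K\}$ are disjoint.
Let $z\in\conv(A\cup B)$. The set $\{\nu\colon\langle z,\nu\rangle>\sigma_K(\nu)\}$ is convex and
contained in $O_1\cup O_2$, hence in one of the two cones. If it lies in $O_1$, then
$\langle z,\cdot\rangle\leq\max(\sigma_K,\sigma_Q)=\sigma_A$, so $z\in A$.
If it lies in $O_2$, then $z\in B$. Thus $A\cup B$ is convex.

Suppose that $z$ lies in the closures of both $A\setminus K$ and $B\setminus K$. Then $|z|_\tau\leq b_1$.
For each $z'\in A\setminus K$, there is a unit vector $\nu$ with
$b\leq\sigma_K(\nu)<\langle z',\nu\rangle\leq\sigma_Q(\nu)$.
Passing to a limit, we find a unit vector $\nu$ with $b\leq\langle z,\nu\rangle\leq\sigma_Q(\nu)$.
In the same way, we find a unit vector $\nu'$ and $q'\in\{q,\bar q\}$ with
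$b\leq\langle z,\nu'\rangle\leq\langle q',\nu'\rangle$. By (\ref{cap}),
\[
|b\nu-q'|_\tau\leq|b\nu-z|_\tau+|z-b\nu'|_\tau+|b\nu'-q'|_\tau\leq3\kappa.
\]
Hence $\sigma_Q(\nu)<b$, a contradiction.
\end{proof}

Let $g_1,\ldots,g_m$ be as in Theorem~D. The map $g_j\circ\pi$ has a holomorphic extension $\hat g_j$
to a neighbourhood of $M$ in~$\C^N$. On a small tube, $\hat g_j$ restricts to the holomorphic extension
of $g_j$, with values in~$M^*$. For small $r$, we may therefore form the compact symmetric sets
\[
Q_j:=\hat g_j(\wb{M_{2r}})\sub M_\rho.
\]

\begin{la}\label{halfspace}
There is $\tau\geq1$ such that, for all sufficiently small $r>0$,
\[
\min_j\sigma_{Q_j}(\nu)<b(r)\quad\mbox{whenever $|\nu|_\tau=1$.}
\]
\end{la}
\begin{proof}
For $z'\in\wb{M_{2r}}$, let $x':=\pi(\re z')$ and let $v$ be the orthogonal projection of $\im z'$
to $T_{x'}M$. Then $|v|\leq2r$. Taylor expansion at $\re z'$ shows that
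\begin{equation}\label{taylor}
\re\hat g_j(z')=g_j(x')+o(1),\qquad\im\hat g_j(z')=T_{x'}g_j(v)+o(r)
\end{equation}
as $r\to0$, uniformly in~$z'$. So there is $C_0\geq1$ such that $|\im z|\leq C_0r$ on all $Q_j$,
for small~$r$. We set $\tau:=2C_0$.

For $x\in M$ and a unit vector $w\in\R^N$, let $\xi_{x,w}\in T_x^*M$ be the covector $v\mapsto w\cdot v$.
By (\ref{contr}), the open sets $\{(x,w)\colon|g_j^*\xi_{x,w}|<\frac18\}$ cover $M\times S^{N-1}$.
By Lebesgue's covering lemma, there is $a>0$ as follows: for all $x_0\in\R^N$ and $w\in S^{N-1}$,
some $j$ satisfies $|g_j^*\xi_{x,w}|<\frac18$ for all $x\in M$ with $|x-x_0|<2a$.
For this~$j$, (\ref{taylor}) gives
\begin{equation}\label{thin}
|w\cdot y|\leq r/2\quad\mbox{for all $x+iy\in Q_j$ with $|x-x_0|<a$,}
\end{equation}
provided that $r$ is below a bound independent of $x_0$ and~$w$.

Now let $|\nu|_\tau=1$ and $b:=b(r)$. Write $b\nu=x_0+iy_0$, choose $w\in S^{N-1}$ with $y_0\in\R w$,
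and choose $j$ as above. For $z=x+iy\in Q_j$, (\ref{quadric}) yields
\begin{align*}
2b\,(\langle z,\nu\rangle-b)&=|z|_\tau^2-b^2-|z-b\nu|_\tau^2\\
&=(1+\tau^2)(|y|^2-r^2)-|x-x_0|^2-\tau^2|y-y_0|^2.
\end{align*}
If $|x-x_0|\geq a$, this is negative as soon as $(1+\tau^2)C_0^2r^2<a^2$.
Otherwise, (\ref{thin}) gives $|y-y_0|^2\geq|y|^2-(w\cdot y)^2\geq|y|^2-r^2/4$.
The expression is then at most
\[
|y|^2-r^2-\tfrac34\tau^2r^2\leq(C_0^2-1-3C_0^2)\,r^2<0.\qedhere
\]
\end{proof}

\noindent{\bf Proof of Theorem D.}
Take $\tau$ and $r<\rho/2$ as in Lemma~\ref{halfspace}, and put $b:=b(r)$.
The open sets $\{\nu\colon\sigma_{Q_j}(\nu)<b\}$ cover the unit sphere for $|\cdot|_\tau$.
Choose $b_1\in\,]b,b(2r)]$ so close to $b$ that each subset of this sphere of diameter at most
$6\kappa/b$ lies in one of them, where $\kappa:=\sqrt{b_1^2-b^2}$.
Choose points $q_1,\ldots,q_\ell$ of norm $b_1$ whose convex hull contains $D(b(r'))$ for some $r'\in\,]r,2r]$.
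For each $i$, there is $j(i)$ such that $\sigma_{Q_{j(i)}}(\nu)<b$ for all unit vectors $\nu$ with
$|b\nu-q_i|_\tau\leq3\kappa$. Define
\[
K_0:=\wb{D(b)},\qquad K_i:=\conv(K_{i-1}\cup\{q_i,\bar q_i\}),\qquad A_i:=\conv(K_{i-1}\cup Q_{j(i)}).
\]
By Lemma~\ref{bump}, each $(K_{i-1},A_i,K_i)$ is a splitting triple.

Let $s\in\,]r,r'[$. For small $\delta>0$, elements of $P_s$ restrict to elements of $P(K_0^\delta)$.
Apply Lemma~\ref{split} $\ell$ times, first to $\gamma$ and then always to the last factor obtained.
With $\delta_i:=8^{-i}\delta$, we get
\[
\gamma=\tilde\alpha_1(\gamma)*\cdots*\tilde\alpha_\ell(\gamma)*\beta(\gamma)
\]
for small real $\gamma$, with admissible maps $\tilde\alpha_i\colon P_s\dto P(A_i^{\delta_i})$ and
$\beta\colon P_s\dto P(K_\ell^{\delta_\ell})$. As $D(b(r'))\sub K_\ell$, we can regard $\beta$ as a map to~$P_{r'}$.
For small~$r$, the action of $g_{j(i)}$ on $V$ extends to a holomorphic bundle isomorphism over a neighbourhood
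of $\wb{M_{2r}}$. Since $Q_{j(i)}\sub A_i$, pullback is then a bounded operator from $E(A_i^{\delta_i})$ to $E_{2r}$
which preserves real elements. The maps $\alpha_i:=g_{j(i)}^*\tilde\alpha_i$ complete the proof.\qed

\section{Infinitesimal properties of normal subgroups}\label{normal}
Fix $f\in G\setminus\{\id\}$, and let $H$ be the normal subgroup of $G$ generated by~$f$.
Let $\ch\sub\cg$ be the linear span of all $h_*X-X$ with $h\in H$ and $X\in\cg$.
The field $h_*X-X$ is the velocity at $t=0$ of the curve
\begin{equation}\label{comm}
c(t):=h\circ\exp(tX)\circ h^{-1}\circ\exp(-tX)=\exp(t\,h_*X)\circ\exp(-tX),
\end{equation}
which lies in~$H$.

\begin{la}\label{onejets}
We have $j_x^1\ch=j_x^1\cg$ for all $x\in M$.
\end{la}
\begin{proof}
Choose $y$ with $f(y)\neq y$, and $X\in\cg$ with $X(y)\neq0$ and $X(f(y))=0$.
Then $f_*X-X\neq0$. This field is analytic and $M$ is connected, so $j_x^\infty\ch\neq\{0\}$.
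Since $H$ is normal, $\ch$ is $G$-invariant. For $Y\in\ch$ and $Z\in\cg$, the curve
$t\mapsto j_x^k(\exp(tZ)^*Y)$ thus lies in the finite-dimensional space $j_x^k\ch$.
Hence $j_x^k[Z,Y]\in j_x^k\ch$ for every~$k$. The closure of $j_x^\infty\ch$ is therefore a non-zero
closed ideal of $\mathfrak l_x$. By \ref{jets}, it equals~$\mathfrak l_x$.
\end{proof}

\begin{la}\label{family}
There are $g_1,\ldots,g_m\in H$ satisfying {\rm(\ref{contr})}.
\end{la}
\begin{proof}
Let $\xi\in T^*M$. As $M$ is compact, the closure of the $H$-orbit of $\xi$ contains an element
$\xi_0$ of least norm, say $\xi_0\in T_x^*M$. If $c(t)$ is a smooth family of diffeomorphisms with $c(0)=\id$
and initial velocity~$Y$, then
\[
\lambda(Y):=\frac{d}{dt}\Big|_{t=0}|c(t)^*\xi_0|^2
\]
is a linear function of $j_x^1Y$. By minimality, it vanishes for the curves (\ref{comm}).
By Lemma~\ref{onejets}, it vanishes on all of~$\cg$. But \ref{jets}\,(a) provides $Y\in\cg$ with
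$\exp(tY)^*\xi_0=e^t\xi_0$, so that $\lambda(Y)=2|\xi_0|^2$. Thus $\xi_0=0$.
Consequently, the open sets $\{\xi\colon|g^*\xi|<\frac18\}$, for $g\in H$, cover the unit sphere bundle of $T^*M$.
Take a finite subcover.
\end{proof}

Let $v_0$ be the constant potential $1$ in case (S), and $v_0:=0$ otherwise. Then $X_{v_0}=0$.

\begin{la}\label{dense}
There is $r_0\in\,]0,\rho]$ such that each $u\in E_\rho^\R$ lies in the closure in $E_{r_0}$ of
\[
F:=\R v_0+\operatorname{span}_\R\{h_*v-v\colon h\in H,\ v\in E_{r_0}^\R,\ h_*v\in E_{r_0}^\R\}.
\]
\end{la}
\begin{proof}
By Lemma~\ref{onejets} and compactness, there are $h_1,\ldots,h_l\in H$ and analytic potentials $u_1,\ldots,u_l$
as follows: with $a_i:=(h_i)_*u_i-u_i$, the $1$-jets of the fields $Y_i:=X_{a_i}$ span $j_x^1\cg$ at every $x\in M$.
Consider the operator
\[
\mathcal D(v_1,\ldots,v_l):=\sum_iL_{a_i}v_i.
\]
Form its adjoint with respect to an analytic metric on $V$ and a positive analytic density $\mu$ on~$M$.
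In case (S), use the standard metric and $\mu=|\omega^{n/2}|$.
The principal symbol of $\Delta:=\mathcal D\mathcal D^*$ is $\sum_i\xi(Y_i)^2\id$.
As the $Y_i$ span each tangent space, $\Delta$ is elliptic.

We claim that $\ker\Delta=\ker\mathcal D^*$ is contained in $\R v_0$. Let $\mathcal D^*w=0$.
Integration by parts shows that the section $\phi:=(w,\cdot)\otimes\mu$ of $V^*\otimes|\Lambda^nT^*M|$
has zero Lie derivative along each~$Y_i$. The Lie derivative of $\phi$ at $x$ depends linearly on the $1$-jet
of the vector field at~$x$. So $\phi$ is annihilated by all of~$\cg$.
In cases (V) and (K), \ref{jets}\,(b) gives $\phi=0$. In case (S), we get $dw=0$. The claim follows.

Each $u\in E_\rho^\R$ is thus congruent to $\mathcal D(\mathcal D^*\cG u)$ modulo $\R v_0$, where $\cG$ is the
Green operator of~$\Delta$. By Lemma~\ref{green}, there is $r_0\leq\rho/2$, independent of~$u$, such that
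\[
u\in\R v_0+\sum_iL_{a_i}\big(E_{2r_0}^\R\big).
\]
We may assume that $u_i,(h_i)_*u_i\in E_{2r_0}$ for all~$i$.
Let $c_i(t)\in H$ be the curve (\ref{comm}) for $h_i$ and $X_{u_i}$. For $v\in E_{2r_0}^\R$ and small $t>0$,
the series (\ref{dyson}) shows that $c_i(t)_*v\in E_{r_0}^\R$ and
\[
c_i(t)_*v=v-tL_{a_i}v+O(t^2)\quad\mbox{in $E_{r_0}$.}
\]
Hence $L_{a_i}v$ lies in the closure of~$F$.
\end{proof}

\section{Proofs of Theorems A and B}
We keep $f$, $H$ and $r_0$ as in Section~\ref{normal}.

\begin{numba}\label{neutral}
For $g\in G$, let $|g|_f$ be the least number of conjugates of $f^{\pm1}$ with product~$g$,
and $|g|_f:=\infty$ if $g\notin H$. Then
\[
\dist(\gamma,\eta):=|\evol(\gamma)\circ\evol(\eta)^{-1}|_f
\]
is a bi-invariant pseudometric on $(P,*)$, with values in $[0,\infty]$. By (\ref{conj}),
\begin{equation}\label{cheap}
\dist(h_*\gamma,\gamma)\leq2|h|_f<\infty\quad\mbox{for all $h\in H$ and $\gamma\in P$.}
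\end{equation}
Call an admissible map $\Phi\colon P_s\dto P_{s'}$ \emph{neutral} if $\dist(\Phi(\gamma),\gamma)$ is bounded
by a finite constant for all real $\gamma$ in some $0$-neighbourhood. Compositions of neutral maps are neutral.
\end{numba}

Theorem~D will give a neutral map which enlarges the tube. The next lemma gives one which shrinks
the tube slightly and has a small derivative.

\begin{la}\label{small}
Let $0<s<s'\leq r_0$ and $\ve>0$. There is a neutral map $S\colon P_{s'}\dto P_s$ with
$\|S'(0)\gamma\|_s\leq\ve\|\gamma\|_{s'}$ for all $\gamma\in P_{s'}^\R$.
\end{la}
\begin{proof}
The inclusion $E_{s'}^\R\to E_s^\R$ factors through the Hilbert space of real, square integrable holomorphic
sections over an intermediate tube. The first of the two maps is compact, by Montel's theorem.
Using orthogonal projections onto finite-dimensional subspaces of its image, we can approximate the inclusion
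in operator norm by finite rank operators with values in $E_{s'}^\R$.
By \ref{scv}\,(b) and Lemma~\ref{dense}, each element of $E_{s'}^\R$ is a limit in $E_s$ of elements of~$F$.
Hence there is an operator
\[
Tu=\lambda_0(u)v_0+\sum_{i=1}^l\lambda_i(u)\big((h_i)_*v_i-v_i\big)
\quad\mbox{with}\quad\|u-Tu\|_s\leq\ve\|u\|_{s'}
\]
for all $u\in E_{s'}^\R$. Here the $\lambda_i$ are continuous linear functionals, $h_i\in H$, and
$v_i,(h_i)_*v_i\in E_{r_0}^\R$. Extend the $\lambda_i$ complex linearly.
For $\gamma\in P_{s'}$, put $\gamma_i(t):=\lambda_i(\gamma(t))v_i$. Then $\gamma_i$ (for $i\geq0$) and
$(h_i)_*\gamma_i$ (for $i\geq1$) are bounded linear functions of $\gamma$ with values in~$P_{s'}$. By \ref{words},
\[
S(\gamma):=\gamma*\gamma_0^{-1}*\big((h_1)_*\gamma_1\big)^{-1}*\gamma_1*\cdots*
\big((h_l)_*\gamma_l\big)^{-1}*\gamma_l
\]
defines an admissible map to $P_s$, with $S'(0)\gamma=\gamma-T\circ\gamma$.
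For real $\gamma$, we have $\evol(\gamma_0)=\id$. Thus $\dist(S(\gamma),\gamma)\leq2\sum_i|h_i|_f$, by~(\ref{cheap}).
\end{proof}

\noindent{\bf Proof of Theorem B.}
Step 1: small curves. Choose $g_1,\ldots,g_m\in H$ as in Lemma~\ref{family}.
Choose $r$ and $r'$ as in Theorem~D, with $2r\leq\min\{R,r_0\}$, and fix $r<s_1<s_2<s_3<r'$.
Applying Theorem~D with $s=s_1$, we obtain an admissible map
\[
\Psi\colon P_{s_1}\dto P_{s_3},\qquad\Psi(\gamma):=\alpha_1(\gamma)*\cdots*\alpha_\ell(\gamma)*\beta(\gamma).
\]
It is neutral, since $\dist(\Psi(\gamma),\gamma)\leq2\sum_i|g_{j(i)}|_f$ by (\ref{cheap}).
Take $S\colon P_{s_2}\dto P_{s_1}$ as in Lemma~\ref{small}, with $\ve\|\Psi'(0)\|<1$.
Then $\Phi:=\Psi\circ S\colon P_{s_2}\dto P_{s_3}$ is neutral, and $\Phi'(0)$ has norm less than~$1$
as an operator on $P_{s_2}^\R$. By \ref{words}, the map
\[
(\zeta,\gamma)\mapsto\gamma-\zeta*\Phi(\gamma)
\]
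from a $0$-neighbourhood in $P_{s_3}^\R\times P_{s_2}^\R$ to $P_{s_2}^\R$ is smooth and vanishes at $(0,0)$.
Its derivative there with respect to $\gamma$ is the invertible operator $\id-\Phi'(0)$.
By the Implicit Function Theorem for Banach spaces, the equation
\[
\gamma=\zeta*\Phi(\gamma)
\]
has a solution $\gamma$ for each small $\zeta$, and $\gamma\to0$ as $\zeta\to0$. Applying the homomorphism $\evol$, we find
\[
\evol(\zeta)=\evol(\gamma)\circ\evol(\Phi(\gamma))^{-1}.
\]
Since $\Phi$ is neutral, there are thus $\ve_0>0$ and $C_3<\infty$ such that
\begin{equation}\label{local}
|\evol(\zeta)|_f\leq C_3\quad\mbox{for all $\zeta\in P_{s_3}^\R$ with $\|\zeta\|_{s_3}\leq\ve_0$.}
\end{equation}

Step 2: subdivision. Let $\gamma\in P_R^\R$ and $a:=1+\int_0^1\|\gamma(t)\|_R\,dt$.
Let $\psi$ be the inverse of the $C^1$-diffeomorphism $t\mapsto a^{-1}\int_0^t(1+\|\gamma(s)\|_R)\,ds$ of $[0,1]$.
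The curve $\zeta:=\psi'\cdot(\gamma\circ\psi)$ satisfies $\evol(\zeta)=\evol(\gamma)$ and $\|\zeta\|_R\leq a$.
Put $k:=\lceil a/\ve_0\rceil$ and $\zeta_j(t):=\frac1k\,\zeta\big(\frac{j-1+t}{k}\big)$ for $j=1,\ldots,k$. Then
\[
\evol(\gamma)=\evol(\zeta_k)\circ\cdots\circ\evol(\zeta_1),
\]
and (\ref{local}) applies to each factor. Hence $|\evol(\gamma)|_f\leq C_3k\leq C_3(1+\ve_0^{-1})\,a$.\qed

\medskip\noindent{\bf Proof of Theorem A.}
The group $G$ is non-trivial, as it contains the flows of the fields in~$\cg$.
By Lemma~\ref{onto}, each $g\in G$ equals $\evol(\gamma)$ for some $R$ and some $\gamma\in P_R^\R$.
By Theorem~B, $g$ lies in the normal subgroup generated by any given $f\in G\setminus\{\id\}$.\qed

\medskip
We record two consequences.

\begin{cor}
\begin{itemize}
\item[\rm(a)] Each element of $G$ is a finite product of maps $\exp(X_u)$ with analytic, time-independent potentials~$u$.
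\item[\rm(b)] If $\mu\colon G\to\R$ is a homogeneous quasimorphism and $R\in\,]0,\rho]$, then there is $C'>0$ with
$|\mu(\evol(\gamma))|\leq C'\int_0^1\|\gamma(t)\|_R\,dt$ for all $\gamma\in P_R^\R$.
\end{itemize}
\end{cor}
\begin{proof}
(a) These products form a non-trivial normal subgroup.

(b) Let $a$ be the integral and $D_\mu$ the defect of~$\mu$. As $\mu$ is conjugation-invariant,
$|\mu(g)|\leq(|\mu(f)|+D_\mu)|g|_f$ for all $g\in G$. After a reparametrization, $\gamma(0)=\gamma(1)=0$.
By concatenation, $\evol(\gamma)^k$ is then the time-one map of a curve in $P_R^\R$ of $L^1$-norm~$ka$.
Theorem~B gives $k|\mu(\evol(\gamma))|\leq C(|\mu(f)|+D_\mu)(1+ka)$. Divide by $k$ and let $k\to\infty$.
\end{proof}

\section{Proof of Theorem C}
(a) Let $H\sub\Aut^\omega$ be a subgroup normalized by $G$, and $h\in H\setminus\{\id\}$.
As in the proof of Lemma~\ref{onejets}, there is $X\in\cg$ with $h_*X\neq X$.
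Then the curve (\ref{comm}) is not constant. It lies in $H\cap G$, since $G$ is normal in $\Aut^\omega$
by~(\ref{conj}). So $H\cap G$ is a non-trivial normal subgroup of~$G$, and $G\sub H$ by Theorem~A.

(b) The flux is a homomorphism from the identity component of the group of smooth $\omega$-preserving
diffeomorphisms to $H^{p-1}(M,\R)/\Gamma$, with kernel $G^\infty$ (see \cite{Ba2}).
Its restriction to $G_+$ has kernel~$G$. The restriction is surjective: each cohomology class contains a
harmonic, hence analytic, form $i_Y\omega$, and $\exp(Y)\in G_+$ has flux $[i_Y\omega]+\Gamma$.
Thus $G_+/G\cong H^{p-1}(M,\R)/\Gamma$ and $[G_+,G_+]\sub G$.
The infinite simple group $G$ is perfect, whence equality holds. The last assertion follows from~(a).\qed

\end{document}
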